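# Dimers on perfect t-embeddings: the limit surface determines the height correlations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chelkak, Laslier and Russkikh proved that the gradients of dimer height correlations on perfect t-embeddings converge to those of the Gaussian free field. They assumed a Lorentz-minimal limit surface and a non-degeneracy condition, Exp-Fat, on the faces. We prove convergence of the correlation functions themselves, with no condition on the faces. Moreover, for every strictly space-like limit surface, minimal or not, the correlations and the inverse Kasteleyn matrix have limits that depend only on the surface.

## 1. Introduction

Let $\mathcal T_m$ be perfect t-embeddings [CLR2] of weighted bipartite graphs that admit dimer covers. Thus $\mathcal T_m$ tiles a polygon by convex black and white faces, and the edge lengths are the dimer weights. The black angles at each inner vertex sum to $\pi$. The polygon is tangential to the unit circle, and the single inner edge at each boundary vertex is a bisector. The polygon has the form
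$$\Omega_m=\{re^{i\phi}:0\le r<1/\cos\xi_m(\phi)\},$$
where $\xi_m$ has slopes $\pm1$. The origami map $\mathcal O_m$ is normalized to equal $\tan\xi_m$ on $\partial\Omega_m$. Let $\hbar_m$ be the centred height function, zero on the boundary, and put
$$H_{n,m}(v_1,\dots,v_n)=\mathbb E[\hbar_m(v_1)\cdots\hbar_m(v_n)].$$

Our only hypothesis is the following.

**(H)** $\xi_m\to\xi$ uniformly, with $\max|\xi|<\pi/2$. In the domain $\Omega$ defined by $\xi$, $\mathcal O_m\to\vartheta$ locally uniformly, and $\vartheta$ is locally Lipschitz with constants smaller than $1$.

Let $S\subset\mathbb R^{2,2}$ be the graph of $\vartheta$. It is *Lorentz-minimal* if it has a conformal harmonic parametrization by $\zeta\in\mathbb D$, as in [CLR2, Assumption 1.1].

### Previous results

The best general result we know is [CLR2, Theorem 1.4]. It assumes (H), Lorentz-minimality, and the conditions Lip and Exp-Fat of [CLR1]. It gives convergence of the $n$-fold differences of $H_{n,m}$. As explained in [CLR2, Remark 1.5], it does not exclude an additional global random constant, and it does not identify the limit of $K^{-1}$. Nor does it bound $K^{-1}$ when both arguments approach the boundary. The convergence theorem of [CLR1] treats $H_{n,m}$ itself, but assumes that the correlations are small near the boundary.

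Applications check Exp-Fat by exact formulas [BNR1] or leave it unchecked [BNR2]. For Tutte embeddings, [BCLR] proves uniform convergence of harmonic functions without Exp-Fat, and states that boundedness of their gradients is unknown in that generality. Results for particular lattices, such as [Hu] and [BMR], do not cover general t-embeddings. We could not consult the full text of the recent preprint [BLR], and use nothing from it.

### New results

**Theorem 1.** Assume (H).

(a) For every $n$, $H_{n,m}$ converges locally uniformly on $n$-tuples of distinct points of $\Omega$. The limit depends only on $S$.

(b) If $S$ is Lorentz-minimal, the limit is the $n$-point function of the Gaussian free field with covariance
$$G(\zeta,\zeta')=\frac1{2\pi^2}\log\left|\frac{1-\bar\zeta\zeta'}{\zeta-\zeta'}\right|.$$

(c) The complexified inverse Kasteleyn matrix $M_m$, defined in §2.3, converges locally uniformly off the diagonal of $\Omega\times\Omega$. The limit depends only on $S$.

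The removal of Exp-Fat rests on a Cauchy estimate valid on every t-embedding.

**Theorem 2.** Let $F$ be t-black-holomorphic on the faces meeting a closed disc $\overline B(z_0,r)$ inside a t-embedding. Let $I$ be the primitive of $F\,dz+\bar F\,d\mathcal O$, and let $z_0$ lie in a black triangle $t$ of any splitting. If $|\mathcal O(z)-\mathcal O(z_0)|\le\kappa r$ for $|z-z_0|=r$, with $\kappa<1$, then
$$|F(t)|\le\frac{\max_{|z-z_0|=r}|I(z)-I(z_0)|}{(1-\kappa)r}.$$

As in [CLR2], we consider correlations at distinct points, and we do not address the existence of perfect t-embeddings.

Section 3 proves Theorem 2 and a boundary version. Sections 4 and 5 bound $K^{-1}$ with both arguments near the boundary. Sections 6, 7 and 8 prove (c), (a) and (b).

The formalism is that of [CLR1, CLR2]. The degree argument is in the spirit of the Radó–Kneser–Choquet theorem and of [KS]. The difference quotient in Proposition 3.2 comes from Bers's theory of pseudoanalytic functions. We use twisted Kasteleyn matrices as in [Du], and §8 follows the scheme of [Ke, CLR2]. We use two standard facts [AIM]: non-constant quasiregular maps are open, and bounded ones extend over punctures.

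## 2. Preliminaries

We usually drop the index $m$, and use the same notation for limit objects. A quantity is *bounded near* a compact set if it is bounded on some fixed neighbourhood of that set, uniformly in large $m$. Equivalently, it is bounded along every sequence of points approaching the set. A primitive is called bounded if its oscillation is bounded.

Every statement has a colour-reversed version, obtained from $\mathcal O\mapsto-\bar{\mathcal O}$, $\xi\mapsto-\xi$. We use these freely.

### 2.1. Boundary geometry

Each face carries a unit complex number $\eta$, such that the edge between $b$ and $w$ is parallel to $\bar\eta_b\bar\eta_w$. We have $d\mathcal O=\eta_w^2dz$ on white faces and $d\mathcal O=\bar\eta_b^2d\bar z$ on black faces. For $c\in\mathbb C$ put
$$T_c=cz+\bar c\,\mathcal O,\qquad T'_c=cz+\bar c\,\bar{\mathcal O}.$$

We identify boundary points with their arguments $\phi$. The functions $\alpha=\phi-\xi$ and $\beta=\phi+\xi$ are nondecreasing. Give each boundary edge the colour of its face. By [CLR2, §2.1], $\alpha$ is constant on white edges, $\beta$ is constant on black edges, and
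$$\begin{aligned}\text{white:}&\quad \bar\eta_w^2=ie^{i\alpha},&(dz,d\mathcal O)&=(ie^{i\alpha},1)\,ds,\\ \text{black:}&\quad \bar\eta_b^2=-ie^{i\beta},&(dz,d\mathcal O)&=(ie^{i\beta},-1)\,ds.\end{aligned}\tag{2.1}$$
The white and black length measures satisfy $ds^\circ\asymp d\beta$ and $ds^\bullet\asymp d\alpha$. On the boundary, direct computation gives
$$T_c+i\bar c=a_c\nu,\qquad \nu=e^{i(\alpha/2+\pi/4)},\qquad a_c=\frac{2\operatorname{Re}(ce^{i(\beta/2-\pi/4)})}{\cos\xi}.\tag{2.2}$$
So $T_c=-i\bar c$ exactly when $ice^{i\beta}=\bar c$, that is, when $T_c$ annihilates the black direction in (2.1). Likewise $T_c=i\bar c$ exactly when $T_c$ annihilates the white direction.

For $\tau\in\{-1,0,1\}$ extend $\mathcal O$ to $\mathbb C$ by
$$\mathcal O^\tau(rq)=r\mathcal O(q)-i\tau(r-1),\qquad q\in\partial\Omega_m,\ r\ge1.$$
The map $\mathcal O^1$ continues each boundary face affinely over the sector beyond it. Outside $\Omega_m$, $\mathcal O^{-1}$ is its conjugate, and $\mathcal O^0$ is the average of the two. Hence all three are 1-Lipschitz, and they converge locally uniformly on $\mathbb C$ to extensions $\vartheta^\tau$ of $\vartheta$.

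For $p\in\partial\Omega$, let $L^\circ(p)$ and $L^\bullet(p)$ be the maximal boundary arcs through $p$ on which $\alpha$ and $\beta$, respectively, are constant. Each is a point or a segment. Put $L(p)=L^\circ(p)\cup L^\bullet(p)$. For $p\in\Omega$ put $L(p)=\{p\}$ and $L^\circ(p)=L^\bullet(p)=\emptyset$.

Call two distinct points a *null pair* if $|\Delta\vartheta^\tau|=|\Delta z|$. Then $\vartheta^\tau$ is isometric on the segment between them, so neither point lies in $\Omega$. For $p,q\in\partial\Omega$,
$$|rq-p|^2-|\vartheta^\tau(rq)-\vartheta(p)|^2=\frac{4r\sin\frac{\Delta\alpha}2\sin\frac{\Delta\beta}2}{\cos\xi(p)\cos\xi(q)}+(1-\tau^2)(r-1)^2.\tag{2.3}$$
Thus if $(p,rq)$ is a null pair, then $q\in L(p)$, and $r=1$ when $\tau=0$. For $c\neq0$, any two points in a fibre of the limit map $T_c$ or $T'_c$ form a null pair.

### 2.2. A fine triangulation

By (H), the widths of all faces tend to zero, although faces near the boundary may be long. Cut the faces by parallel chords into small pieces, and make all chord endpoints vertices. At each end of each black boundary edge, cut a tiny triangle, called an *ear*, off the black face. Then triangulate all pieces.

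This gives a triangulation with mesh tending to zero and with no vertex inside an original face. As in [CLR1, §5], we regard each chord as a two-sided face of the opposite colour. On the dimer graph, these operations replace edges by parallel edges and split vertices by inserting 2-valent vertices. They preserve the law of $\hbar$ at the original vertices.

Let $bw^*$ be the edge between $b$ and $w$, oriented with $b$ on its right. We use the real Kasteleyn matrix $K(b,w)=\eta_b\eta_w\,dz(bw^*)$ of the refined graph.

### 2.3. Holomorphic functions

A real function $f$ on white faces is *holomorphic* in a region if $Kf(b)=0$ for all black faces there with no side on $\partial\Omega_m$. It is *standard* if this also holds for those with such a side.

On a black triangle, define $\nabla f\in\mathbb C$ by $\operatorname{Re}(\bar\eta_w\nabla f)=f(w)$ for two fixed white neighbours $w$. This is the "true complex value" of [CLR1]. For a white triangle $w$, choose an edge touching it that lies on the boundary of its original face. Let $\nabla f(w)$ be the value on the black triangle across that edge, or $\eta_wf(w)$ if there is none.

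Where $f$ is holomorphic, the form
$$dI_f=\nabla f\,dz+\overline{\nabla f}\,d\mathcal O$$
is closed. On white faces it equals $2\eta_wf(w)\,dz$. On a black face $b$ it takes values in $\bar\eta_b\mathbb R$. Hence **$I_f$ has nonnegative Jacobian.** If $f$ is standard, $I_f$ is constant along black boundary edges. The *constants* $f_c(w)=\operatorname{Re}(\bar\eta_wc)$ are holomorphic, with primitive $T_c$.

For functions $g$ on black faces use $K^T$ and $\bar{\mathcal O}$ instead. The constants $g_c$ have primitive $T'_c$.

For holomorphic $f$ and $g$ put
$$f\star g=\frac{dI_f\,dI_g}{4\,dz}=\tfrac12\operatorname{Re}\big(\nabla f\,\nabla g\,dz+\overline{\nabla f}\,\nabla g\,d\mathcal O\big)=:(\nabla g)^Td\Sigma\,\nabla f.$$
Here $\mathbb C=\mathbb R^2$, and $d\Sigma$ is a $2\times2$ matrix of bounded forms. The form $f\star g$ is closed, and its integral along $bw^*$ is $g(b)K(b,w)f(w)$. It vanishes along the boundary where $f$ and $g$ are standard.

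Applying $\nabla$ to both variables of $K^{-1}(w,b)$ gives a real $2\times2$ matrix $M_m(z,z')$. It encodes the functions $F^{[\pm\pm]}$ of [CLR2].

A corner $v$ of a triangle is *flat* for a map if the image of $v$ lies strictly between the images of the other two vertices. A function satisfies the *maximum principle* if its maximum over any vertex set is attained on $\partial\Omega_m$ or at a vertex with a neighbour outside the set.

**Lemma 2.1** (cf. [CLR2, Lemma 4.5]).

1. If $f$ is holomorphic and nonzero on all white faces at an inner vertex $v$, then $I_f$ has an odd number of flat black corners at $v$.
2. Primitives of $f\star g$ satisfy the maximum principle. In particular, so do all real projections of $I_f$.
3. For generic $c$, so does any function that is a convex function of $T'_c$ on each white triangle.

*Proof.* For the edges $[v,z_i]$ put $k_i=\eta_b\eta_w(z_i-v)\in\mathbb R$. In the alternating product of the $k_i$ the $\eta$'s cancel, so the angle condition gives $\prod k_i<0$. This proves 1.

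It also shows that the increments of $\int f\star g$ at $v$ have negative product if $f$ and $g$ never vanish. Perturbing by small generic constants gives 2.

For 3, choose a maximizer whose image under $T'_c$ is an extreme point of the images of all maximizers. If it is an inner vertex, it has a flat white corner. The two other vertices of that triangle cannot both be in the set, since both would be maximizers. ∎

### 2.4. Paths

Edge paths will contain no boundary edges. Such an edge can be replaced by the other two sides of its triangle. Let $\theta_\gamma(bw)$ be the signed number of times $\gamma$ traverses $bw^*$, and put $D_\gamma(b,w)=\theta_\gamma(bw)K(b,w)$. If $f$ and $g$ are holomorphic near $\gamma$, then
$$g^TD_\gamma f=\int_\gamma f\star g.$$

A polygonal path is discretized by an edge path that follows it within $o(1)$. By closedness, we may integrate along the polygonal path itself, up to pieces of length $o(1)$. So these integrals are bounded when the gradients are bounded, and converge when the gradients converge uniformly to continuous limits.

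Suppose $\gamma$ and $\tilde\gamma$ have the same endpoints, except that a boundary endpoint may move along the boundary. Then
$$\theta_{\tilde\gamma}(bw)-\theta_\gamma(bw)=\chi(w)-\chi(b),\tag{2.4}$$
where $\chi$ is a winding number, locally constant off the two paths.

For $u=K^{-1}D_\gamma f$, define $dI_u$ on each black triangle $b$ from the values $u(w)-\theta_\gamma(bw)f(w)$. This form is closed off $\gamma$ and vanishes along black boundary edges. Its tangential jump across $\gamma$, left minus right, is $dI_f$.

## 3. Cauchy estimates

**Lemma 3.1.** Let $D$ be a bounded convex open set, with $\overline D\subset\Omega_m$ or $0\notin D$. Let $f$ be standard on $\overline D\cap\overline\Omega_m$, let $t$ be a black triangle meeting $D$, and put $c=\nabla f(t)$.

Suppose $\mathcal O$ and $I_f$ have Lipschitz extensions to $\overline D$ such that $T_{\tilde c}-I_f$ has nonnegative Jacobian for all $\tilde c$ near $c$. The map $E=T_c-I_f$ takes a constant value $y$ on $t$. If $y\notin E(\partial D)$ and $\deg(E,D,y)=1$, then $D$ contains an ear on which $\nabla f=c$.

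*Proof.* Suppose there is no such ear. Let $\mathcal S$ be the set of black triangles joined to $t$, through shared vertices, by a chain of black triangles with $\nabla f=c$. We have $E=y$ on these triangles, so they lie in $D$.

Let $v$ be an extreme point of their convex hull. Since $\mathcal S$ contains no ear, $v$ is an inner vertex or lies inside a black boundary edge. In the second case, attach a formal outer white face with $f=0$. In both cases the black angles at $v$ sum to $\pi$. Hence Lemma 2.1(1) applies at $v$, and some black triangle at $v$ is not in $\mathcal S$.

*Three flat corners.* In the cyclic order of black triangles at $v$, take a maximal run of triangles from $\mathcal S$. Let $w',w''$ be the white faces bounding the run, and let $t',t''$ be the next black triangles. On each of $t',t''$, the map $E$ is constant along exactly one of the two sides at $v$. In particular $t'\ne t''$.

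The lines $\eta_{w'}\mathbb R$ and $\eta_{w''}\mathbb R$ differ by the total black angle of the run, which lies in $(0,\pi)$. So the signs of $f_\epsilon(w')$ and $f_\epsilon(w'')$ can be prescribed independently, with $\epsilon$ arbitrarily small. Choose them so that $t'$ and $t''$ are both flat at $v$ for $E'=E+T_\epsilon$. Take $\epsilon$ generic, so that $E'$ separates vertices and is non-constant on every edge. By parity, $E'$ has at least three flat black corners at $v$.

*Double covering.* From each flat corner, follow the level line $E'=E'(v)$ through the original black face. It meets no other vertex, crosses each chord at most once, and stays in $D$. It therefore ends inside an edge on the boundary of that face. Different corners give different endpoints. If the edge is not on $\partial\Omega_m$, the white triangle behind it is mapped by a similarity and covers a half-disc centred at $E'(v)$.

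The map $E'$ is injective on the part in $D$ of each black boundary edge. Distinct black boundary faces lie in sectors that meet only at $0$. So at most one level line ends on $\partial\Omega_m$, and none does if $v\in\partial\Omega_m$. If $v$ is an inner vertex, its white corners contribute a further angle $\pi$.

In all cases, disjoint white regions cover a total angle of at least $3\pi$ around $E'(v)$. Hence an open set of values near $y$ is covered twice. Since the Jacobian is nonnegative, this contradicts degree $1$. ∎

**Proof of Theorem 2.** When $\overline D$ lies inside the domain, Lemma 3.1 uses neither perfectness nor small mesh, and $D$ contains no ear. Suppose $c=F(t)$ violates the bound. Then on the circle $|z-z_0|=r$,
$$|E(z)-E(z_0)-c(z-z_0)|<|c|r.$$
So the degree is $1$, a contradiction. ∎

**Proposition 3.2.** Let $f_m$ be holomorphic with bounded primitives in a disc in $\Omega$. Then a subsequence of $\nabla f_m$ converges locally uniformly to a continuous function $F$. The primitives converge to a locally quasiregular map $I$ with $dI=F\,dz+\bar F\,d\vartheta$.

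*Proof.* By Theorem 2, the primitives are locally uniformly Lipschitz. Let $I$ be a subsequential limit. Weak continuity of Jacobians shows that, at almost every point, $\det D(I-T_c)\ge0$ for all $c$.

At such a point choose $c$ with $\partial_x(I-T_c)=0$. The first variation in $c$ then forces $\partial_y(I-T_c)=0$. So $dI=F\,dz+\bar F\,d\vartheta$ almost everywhere, for some function $F$. By (H), $I$ is locally quasiregular.

Fix $z_0$. Near $z_0$, define a bounded function $c(z)$ by
$$I(z)-I(z_0)=c(z)(z-z_0)+\overline{c(z)}\,(\vartheta(z)-\vartheta(z_0)).$$
Differentiating gives
$$(z-z_0)\,dc+(\vartheta-\vartheta(z_0))\,d\bar c=(F-c)\,dz+\overline{(F-c)}\,d\vartheta.$$
Thus $c$ is quasiregular in a punctured disc, and has a limit $c_0$ at $z_0$. Hence $I-T_{c_0}$ has oscillation $o(r)$ on $B(z_0,r)$. Theorem 2, applied to $f_m-f_{c_0}$, gives $\nabla f_m(z_m)\to c_0$ whenever $z_m\to z_0$. This holds for every $z_0$, which proves the claim. ∎

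For a point $x$ on a white boundary edge, let $w_x$ be the triangle having $x$ on its boundary side. Define $b_y$ similarly.

**Proposition 3.3.** Let $p\in\overline\Omega$. Suppose $f_m$ is standard with bounded primitive near $L(p)$, and $f_m(w_x)$ is bounded near $L^\bullet(p)$. Then $\nabla f_m$ is bounded near $p$.

*Proof.* For $p\in\Omega$ this is Theorem 2. Let $p\in\partial\Omega$, and suppose the claim fails along black triangles $t_m\to p$. Rescale so that $c_m=\nabla f_m(t_m)\to c$, with $|c|=1$. Now the primitives tend to $0$ near $L(p)$, and the boundary values tend to $0$ near $L^\bullet(p)$.

Put $\tau=\pm1$ if $T_c(p)=\mp i\bar c$, and $\tau=0$ otherwise. Extend $T_c$ using $\vartheta^\tau$, and let $Z$ be its fibre through $p$. We claim that
$$Z=L^\bullet(p),\quad L^\circ(p),\quad\{p\}\qquad\text{for }\tau=1,\ -1,\ 0\text{ respectively}.$$
By (2.3), every point of $Z$ has the form $rq$ with $q\in L(p)$. If $\tau=0$, then $r=1$, and $T_c$ is injective on both segments through $p$.

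If $\tau=1$, the equation of $Z$ is $r(T_c(q)-i\bar c)=-2i\bar c$. It implies $T_c(q)-T_c(p)\in i\bar c\,\mathbb R$. Along $L^\circ(p)$ we have $dT_c=\bar c(1+e^{-2i\xi(p)})\,ds$, which is not parallel to $i\bar c$. So $q\in L^\bullet(p)$, where $T_c$ is constant, and then $r=1$. The case $\tau=-1$ is symmetric.

Let $D$ be a small convex neighbourhood of $Z$. We extend $I=I_{f_m}$ to $\overline D$ so that $T_{\tilde c}-I$ has nonnegative Jacobian for $\tilde c$ near $c$.

- **$\tau=-1$.** Put $I(rq)=I(q)$. Beyond black edges, $T_{\tilde c}-I$ is complex affine. Beyond white edges, it takes values in a line parallel to $\bar\eta_w$.
- **$\tau=1$.** Put $I(rq)=I(q)+(r-1)V(q)$, with $V(q)=2\eta_wf(w)q$ on the white edges whose sectors meet $D$. On black edges interpolate $V$ linearly, using $0$ at an endpoint where it is undefined. The inner edge at a boundary vertex is radial, so $V\in\bar\eta_b\mathbb R$ on black edges. Thus $T_{\tilde c}-I$ is complex affine beyond white edges, and takes values in a line beyond black edges.
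- **$\tau=0$.** Put $I(rq)=I(q)$, so that $dI\to0$ uniformly outside $\Omega_m$. There the Jacobian of $T_{\tilde c}$ is the average of those for $\tau=\pm1$. It equals $\frac12|dT_{\tilde c}/ds|^2$, which is bounded below near $p$.

In each case $T_{c_m}-I\to T_c$ uniformly on $\overline D$. Since $\vartheta^\tau$ is 1-Lipschitz, the homotopy $c(z-p)+s\bar c(\vartheta^\tau(z)-\vartheta(p))$, $0\le s\le1$, has no zero on $\partial D$. So the degree is $1$ for large $m$.

Lemma 3.1 gives ears with $\nabla f_m=c_m$. By its proof they lie in the fibre through $t_m$, so they accumulate on $Z$. Since $f_m$ is standard, $T_{c_m}$ is constant along their boundary sides. By (2.2), $T_c=-i\bar c$ on $Z$, so $\tau=1$ and $Z=L^\bullet(p)$.

But the angle of an ear at its original boundary vertex is $\pi/2\pm\xi_m$. Hence $|c_m|\le C|f_m(w_x)|$ for the white boundary triangle at that vertex. The right side tends to $0$, a contradiction. ∎

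## 4. Sources on the boundary

Put $A(x,y)=|K^{-1}(w_x,b_y)|$. This quantity is unchanged by the refinement. It is the partition function with the two boundary vertices removed, divided by the full partition function. For $|x-y|<2\pi$ put $k(x,y)=\operatorname{sgn}(x-y)A(x,y)$.

We use two known facts. The first is the sign rule from the proof of [CLR2, Lemma 3.2], obtained by adding an edge in the outer face:
$$\eta_{w_x}\eta_{b_y}K^{-1}(w_x,b_y)=k(x,y)\,e^{-i(\alpha(x)+\beta(y))/2}.$$
The second is a consequence of Kuo's condensation identity [Ku]. If $x,x',y,y'$ are in cyclic order, in either direction, then
$$A(x,y)A(x',y')\le A(x,y')A(x',y).\tag{4.1}$$

The sides of each face sum to zero. So the row and column sums of the matrix $dz(bw^*)$ are given by the boundary sides (2.1). Multiplying by the inverse matrix gives, on any period $P$,
$$\int_Pk\,e^{i\beta(y)/2}ds^\bullet(y)=-ie^{i\alpha(x)/2},\qquad\int_Pk\,e^{i\alpha(x)/2}ds^\circ(x)=ie^{i\beta(y)/2}.\tag{4.2}$$
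Start the period at $x$ or at $y$, respectively, rotate, and take imaginary parts. This gives
$$\int A\,\Big|\sin\frac{\beta(y)-\beta(x)}2\Big|\,ds^\bullet(y)\le1,\qquad\int A\,\Big|\sin\frac{\alpha(x)-\alpha(y)}2\Big|\,ds^\circ(x)\le1.\tag{4.3}$$

Let $\mu=A\,ds^\circ ds^\bullet$. For boundary points $x,y$, boundary arcs $X,Y$, and unit constants $c,c'$, define
$$f^y=K^{-1}(\cdot,b_y),\quad g^x=K^{-1}(w_x,\cdot),\quad f^Y=K^{-1}(1_YKf_c),\quad g^X=K^{-T}(1_XK^Tg_{c'}).$$
Arc endpoints are rounded to vertices. All four functions are holomorphic everywhere. On black boundary edges $dI_{f^Y}=1_Y\,dT_c$, and $|f^Y(w_x)|\le\int_YA(x,y)\,ds^\bullet$.

**Lemma 4.1.** The primitive of $f^Y$ is bounded on $\overline\Omega_m$, uniformly in $Y$.

*Proof.* We first show that $\mu(X\times Y)\le C$ for disjoint arcs. Pairs $(x,y)$ at circular distance at least $\epsilon$ have bounded mass by (4.3), since one of the two sines is then bounded below.

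For close pairs separated by a point $a$, take $P=[a-\pi,a+\pi]$ and
$$\tilde k=k\,\sin\frac{\alpha(x)-\alpha(a-\pi)}2\,\sin\frac{\beta(y)-\beta(a-\pi)}2.$$
By (4.2), the row and column integrals of $\tilde k$ have modulus at most $1$. Therefore
$$\iint_{(x-a)(y-a)<0}|\tilde k|=\iint_{x>a}\tilde k-\iint_{y>a}\tilde k\le C.$$
Both sines are bounded below near $a$. This proves the bound on $\mu$.

The white edges of an arc $X$ contribute
$$i\int_X\!\int_Yk\,e^{i\alpha(x)/2}\big(ice^{i\beta(y)/2}-\bar ce^{-i\beta(y)/2}\big)\,ds^\bullet ds^\circ$$
to the increment of $I_{f^Y}$. Split $X\times Y$ into boundedly many products of disjoint intervals and squares $J\times J$. By (4.2), the integral over $J\times J$ is $O(1)$ minus the integral over $J\times(P\setminus J)$. So $I_{f^Y}$ is bounded on the boundary, and the maximum principle finishes the proof. ∎

**Lemma 4.2.** Let $I$ be a Lipschitz function on $\partial\Omega_m$ or $\partial\Omega$, with $\operatorname{Im}(\bar\nu\,dI)=\frac12\rho\,d\alpha$ for a bounded function $\rho$. Then
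$$\frac12\oint\operatorname{Im}(\bar I\,dI)\le\frac14\oint\rho^2d\alpha.$$

*Proof.* Write $I=\nu(a+ih)$ with $a,h$ real. The hypothesis says $dh=\frac12(\rho-a)\,d\alpha$. So $h$ is a Lipschitz function of $\alpha$, with $h(\alpha+2\pi)=-h(\alpha)$. After an integration by parts, the left side equals $\frac14\oint(\rho^2+h^2-4h'^2)\,d\alpha$. Wirtinger's inequality for antiperiodic functions gives $\int h^2\le4\int h'^2$. ∎

**Lemma 4.3.** If $y_m\to y$, the primitive of $f^{y_m}$ is bounded near every compact subset of $\overline\Omega\setminus L^\circ(y)$.

*Proof.* Normalize the primitive $I$ to vanish at a boundary point away from $L^\circ(y)$, and put $\nu_0=\nu(y_m)$. By (4.3), $\operatorname{Im}(\bar\nu_0I)$ has total variation at most $4$ on the boundary. Hence $|\operatorname{Im}(\bar\nu_0I)|\le4$ everywhere. Also by (4.3), $I$ is bounded on the boundary outside any neighbourhood of $L^\circ(y)$.

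Let vertices $z_m$ tend to $z\notin L^\circ(y)$. In the limit, $\operatorname{Im}\bar\nu_0(T_c(z)-T_c(y))$ vanishes for all $c$ if and only if
$$z-y=ie^{i\alpha(y)}\,\overline{\vartheta(z)-\vartheta(y)}.$$
By (2.1) and (2.3), this holds exactly on $L^\circ(y)$. So we can choose a generic $c$ for which that imaginary part exceeds $20$.

The map $E=I+T_c$ sends $\partial\Omega_m$ into the union of a fixed disc and the strip $|\operatorname{Im}\bar\nu_0(\,\cdot-T_c(y))|\le6$. Outside this union its degree is zero. Its Jacobian is nonnegative, and positive on white triangles. So all white triangles, and hence all vertices, are mapped into the union. The point $E(z_m)$ is not in the strip, so it lies in the disc. ∎

**Lemma 4.4.** If $L^\bullet(x)\cap L^\circ(y)=\emptyset$, then $A$ is bounded near $(x,y)$.

*Proof.* The complement of $L^\bullet(x)\cup L^\circ(y)$ in $\partial\Omega$ consists of two open arcs. Both $\alpha$ and $\beta$ are non-constant on each of them. Choose a closed arc $X$ in one with $\int_Xd\beta>0$, and a closed arc $Y$ in the other with $\int_Yd\alpha>0$. Integrating (4.1) and using (4.3), we get
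$$A(x_m,y_m)\,\mu(X\times Y)\le C\qquad\text{whenever }(x_m,y_m)\to(x,y).$$
It remains to show that $\liminf\mu(X\times Y)>0$.

For holomorphic functions, Stokes' formula gives
$$\langle f,\tilde f\rangle:=4\int_{\text{white faces}}f\tilde f=\frac12\oint\operatorname{Im}(\bar I_f\,dI_{\tilde f}).$$
By (2.2), $I_{f^Y}$ satisfies the hypothesis of Lemma 4.2 with $\rho=1_Ya_c$. Using the primitive $T_c+i\bar c$ for $f_c$, we obtain
$$\langle f^Y,f^Y\rangle\le\frac14\int_Ya_c^2\,d\alpha=\langle f_c,f^Y\rangle.$$
Choose $c\in\{1,i\}$ so that the middle term has a positive limit. By Cauchy–Schwarz, a thin boundary layer contributes little to $\langle f_c,f^Y\rangle$. So every subsequential limit $U$ of $\nabla f^Y$ in $\Omega$ is not identically zero. Such limits exist by Lemma 4.1 and Proposition 3.2.

By quasiregularity, $U\ne0$ on a dense open set. The same holds for limits of $\nabla g^X$, with a suitable $c'$. Hence the oscillation of the primitive of $f^Y\star g^X$ is bounded below.

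On the boundary, this form is supported on the white edges of $X$ and the black edges of $Y$. Its total variation is at most $2\mu(X\times Y)$. The maximum principle now gives the required lower bound. ∎

## 5. The two-point estimate

**Lemma 5.1.** Let $\gamma,\gamma'$ be disjoint edge paths. Suppose the net angle that each subtends at either endpoint of the other is at most $\Lambda$ in modulus. Then, for $|c|=|c'|=1$,
$$|g_{c'}^TD_{\gamma'}K^{-1}D_\gamma f_c|\le C(1+\Lambda).$$

*Proof.* We may take $c'$ generic. Put $u=K^{-1}D_\gamma f_c$, $T=T'_{c'}$ and $\ell=\frac12\operatorname{Re}(cT)$. We must bound the integral along $\gamma'$ of $\omega=\frac12\operatorname{Re}(c'dI_u)$. This form jumps by $d\ell$ across $\gamma$. For every boundary arc $X$, Lemma 4.1 gives
$$\int_X\omega=-u^T1_XK^Tg_{c'}=-\int_\gamma f_c\star g^X=O(1).\tag{5.1}$$

Let $\gamma$ run from $a$ to $a'$, and put
$$\Theta_a(z)=\frac1{2\pi}(\ell(z)-\ell(a))\arg(T(z)-T(a)),$$
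with $\Theta_a=0$ where $T(z)=T(a)$. Since $\mathcal O$ is 1-Lipschitz, this argument can be chosen within $\pi/2$ of $\arg c'+\arg(z-a)$. So branches of $\Theta_a$ correspond to branches of $\arg(z-a)$.

Couple the branches of $\Theta_a$ and $\Theta_{a'}$ by requiring $\arg(z-a')-\arg(z-a)$ to be the angle subtended by $\gamma$ at $z$. Then $d(\Theta_{a'}-\Theta_a)$ is well defined on each triangle and has the same jump as $\omega$. Hence
$$\omega=dH+d(\Theta_{a'}-\Theta_a)$$
for a single-valued continuous function $H$. The arguments stay bounded along one turn of the star-shaped boundary. So (5.1) shows that $H$ has bounded oscillation on $\partial\Omega_m$.

On a white triangle, $T$ takes values in a line, and $\int\omega$ is an affine function of $T$. We claim that $\pm\Theta_a+|T-T(a)|$ is a convex function of $T$ there.

In polar coordinates about $T(a)$, we have $\Theta_a=r\varphi(\theta)$ with $\varphi=\theta\cos(\theta-\theta_0)/4\pi$. Since $|\varphi''+\varphi|\le1$, the claim holds on lines avoiding $T(a)$. On a line through $T(a)$, the argument jumps by an odd multiple of $\pi$. As $\arg(z-a)$ varies by at most $\pi$ on a triangle, the jump is $\pm\pi$. The resulting kink is dominated by that of $|T-T(a)|$.

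Lemma 2.1(3) therefore applies to $\pm H+|T-T(a)|+|T-T(a')|$. So $H$ has bounded oscillation everywhere. The increment of $\Theta_{a'}-\Theta_a$ along $\gamma'$ is $O(1+\Lambda)$. ∎

**Theorem 5.2.** If $p,q\in\overline\Omega$ and $L(p)\cap L(q)=\emptyset$, then $M_m$ is bounded near $(p,q)$.

*Proof.* We apply Proposition 3.3 three times.

*Step 1.* Let $x_m\to x\in\partial\Omega$, with $L^\bullet(x)\cap L(q)=\emptyset$. The function $g^{x_m}$ is standard near $L(q)$, and its primitive is bounded there by Lemma 4.3. Its boundary values are bounded near $L^\circ(q)$ by Lemma 4.4. So its gradient is bounded near $q$.

*Step 2.* Take disjoint compact neighbourhoods $N,N'$ of $L(p),L(q)$. Any two vertices near $L(p)$ are joined in $N\cap\overline\Omega_m$ by a polygonal path $\gamma'$ with boundedly many segments. The same holds for $N'$.

Put $g=K^{-T}D_{\gamma'}^Tg_{c'}$. It is standard near $L(q)$, and its primitive is bounded there by Lemma 5.1. Moreover $g(b_y)=\int_{\gamma'}f^y\star g_{c'}$ is bounded near $L^\circ(q)$ by Lemma 4.3. So $\nabla g$ is bounded near $q$.

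*Step 3.* Let $z'_m\to q$. Let $f$ be a real component of the gradient of $K^{-1}$ in its second variable, evaluated at $z'_m$. It is standard near $L(p)$. Step 2 bounds its primitive there, and Step 1 bounds its boundary values near $L^\bullet(p)$. So $\nabla f$ is bounded near $p$. ∎

## 6. Proof of Theorem 1(c)

By Theorem 5.2 and Proposition 3.2, applied in each variable, $M_m$ has locally uniform subsequential limits $M$ off the diagonal.

Fix $c$ and a segment $\gamma=[a,a']\subset\Omega$. Off $\gamma$, the gradients of $K^{-1}D_\gamma f_c$ converge to
$$U(z)=\int_\gamma M(z,z')\,d\Sigma(z')\,c.\tag{6.1}$$
The primitive $I$ of $U\,dz+\bar U\,d\vartheta$ has three properties.

1. It continues across the open segment, as one sees by moving $\gamma$ with (2.4). Its monodromy is $T_c-T_c(a')$ around $a'$, and $-(T_c-T_c(a))$ around $a$.
2. Its branches are bounded on slit neighbourhoods of $a$ and $a'$, by Lemma 5.1.
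3. It is Lipschitz near $\partial\Omega$, and $\operatorname{Im}(\bar\nu\,dI)=0$ along $\partial\Omega$. Indeed, the discrete primitives satisfy this boundary condition and are uniformly Lipschitz near the boundary by Theorem 5.2, while $\nu_m\to\nu$ uniformly.

Take two subsequential limits, possibly from different sequences of graphs with the same $S$. The difference $I_0$ of their primitives is single-valued and locally quasiregular off $\{a,a'\}$. By property 2, it extends over $a$ and $a'$. Lemma 4.2 with $\rho=0$ gives
$$\int_\Omega\det DI_0=\frac12\oint\operatorname{Im}(\bar I_0\,dI_0)\le0.$$
So $I_0$ is constant, and $U$ is determined by $S$.

As $\gamma$ and $c$ vary, (6.1) determines the primitives of the rows of $M(z,\cdot)$. Hence it determines $M$. ∎

## 7. Proof of Theorem 1(a)

### 7.1. Cumulants

A *cut* is a simple polygonal path from a point of $\Omega$ to $\partial\Omega$, otherwise contained in $\Omega$ and radial near its end. We discretize cuts by simple edge paths that meet the boundary only at their ends.

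Let $v_{j,m}\to v_j$, where the $v_j\in\Omega$ are distinct. Take disjoint cuts $\gamma_j$ starting at these points. Up to a deterministic constant, $\hbar(v_{j,m})$ is the sum of $\theta_{\gamma_j}$ over the dimers.

Let $K_s$ have entries $K\exp(\sum s_j\theta_{\gamma_j})$. For a set $J$ of indices, put $R_J=(\prod_{j\in J}\partial_{s_j})K_s^{-1}|_{s=0}$. Let $M_J$ be its gradient in both variables, so that $M_\emptyset=M_m$. Since $R_J=-\sum_{j\in J}K^{-1}D_{\gamma_j}R_{J\setminus j}$, we have, off the cuts,
$$M_J(z,z')=-\sum_{j\in J}\int_{\gamma_j}M_\emptyset(z,y)\,d\Sigma(y)\,M_{J\setminus j}(y,z').\tag{7.1}$$
By Kasteleyn's theorem, the joint cumulant of $n\ge2$ heights is
$$\kappa_n=\partial_{s_1}\cdots\partial_{s_n}\log\det K_s\big|_{0}=\operatorname{tr}(D_{\gamma_n}R_J)=\int_{\gamma_n}\operatorname{tr}\big(d\Sigma(z)M_J(z,z)\big),\tag{7.2}$$
where $J=\{1,\dots,n-1\}$.

By (2.4), moving the cuts conjugates $K_s$ by diagonal matrices. For the moved cuts we get
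$$\tilde R_J(w,b)=\sum_{J'\subset J}R_{J'}(w,b)\prod_{j\in J\setminus J'}(\chi_j(b)-\chi_j(w)).\tag{7.3}$$

The boundary need not contain three points with pairwise disjoint sets $L$. The Aztec diamond is an example. We therefore work with only two boundary locations.

All but countably many level sets of $\alpha$ are points, and $\max|\alpha-\beta|<\pi$. So there are $p_1,p_2$ with $L^\circ(p_i)=\{p_i\}$ and $\beta(p_1)\not\equiv\beta(p_2)\pmod{2\pi}$. Sufficiently small open arcs $\Gamma_i\ni p_i$ then satisfy
$$\beta(L(p))\cap\beta(L(q))=\emptyset\pmod{2\pi}\qquad(p\in\Gamma_1,\ q\in\Gamma_2).\tag{7.4}$$

### 7.2. One cut

**Lemma 7.1.** Let $\gamma$ be a cut from $v$ to $p$. Let $f$ be standard with bounded gradient near $\gamma$, and put $u=K^{-1}D_\gamma f$. Suppose $\int_X|u(w_x)|\,ds^\circ=O(1)$ for an open arc $X\supset L(p)$. Then $I_u$ is bounded on the slit domain, outside any fixed disc $B$ about $v$.

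*Proof.* Let $X'$ be an arc disjoint from $X$. By Lemma 4.1, (4.3) and Proposition 3.3, $\nabla g^{X'}$ is bounded near $\gamma$, uniformly in $X'$. The identity (5.1), with $f$ in place of $f_c$, then bounds the increment of $I_u$ along $X'$. Together with the hypothesis, this bounds $I_u$ on the boundary.

By Theorem 5.2, $\nabla u$ is bounded on compact subsets of $\Omega\setminus\gamma$. Moving the cut locally gives the same bound up to both sides of $\gamma\setminus\{v,p\}$.

Choose $c'$ so that the limit of $T=T'_{c'}$ is injective on both $L^\circ(p)$ and $L^\bullet(p)$. This excludes only finitely many directions. Then every fibre in $\overline\Omega$ that meets $\Omega\cup\{p\}$ is a single point. Take $B$ small. Let $H=\frac12\operatorname{Re}(c'I_u)$, redefined inside $B$ to equal one of its values on $\partial B$.

Near every fibre, $H$ is within $O(1)$ of a primitive $\tilde H$ of $\tilde u\star g_{c'}$, for some holomorphic $\tilde u$. Indeed, we take $\tilde u=u$ away from $\gamma\cup\overline B$, its continuation across the cut near $\gamma\setminus\overline B$, and $\tilde u=0$ near $\overline B$. By compactness, this holds on all sets $\{|T-y|\le r\}$, for some fixed $r>0$.

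Let the vertex $z_*$ maximize $H+\Lambda|T|^2$. Apply the maximum principle to $\tilde H+2\Lambda\operatorname{Re}(\overline{T(z_*)}\,T)$ on $\{|T-T(z_*)|\le r\}$. We obtain a vertex $z$, either on $\partial\Omega_m$ or with $|T(z)-T(z_*)|\ge r/2$, such that
$$(H+\Lambda|T|^2)(z)\ge(H+\Lambda|T|^2)(z_*)+\Lambda|T(z)-T(z_*)|^2-O(1).$$
The error does not depend on $\Lambda$. For a large fixed $\Lambda$, the vertex $z$ must therefore lie on the boundary. Hence $\max H\le\max_{\partial\Omega_m}H+O(1)$. Apply this to $\pm c'$ for two independent directions $c'$. ∎

**Lemma 7.2.** Let $p$ and $q$ lie on different arcs $\Gamma_i$. For a cut avoiding $L(p)\cup L(q)$, $M_{\{1\}}$ is bounded near $(p,q)$.

*Proof.* Write $R=R_{\{1\}}$. The primitive of $f^y\star g^x$ is constant along the boundary, apart from increments $\pm A(x,y)$ on two edges. So, for every cut, the maximum principle gives
$$|R(w_x,b_y)|=\Big|\int_{\gamma_1}f^y\star g^x\Big|\le A(x,y).\tag{7.5}$$

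Let $x_m\to x\in L(p)$. By (7.4), Step 1 of Theorem 5.2 applies to $g=g^{x_m}$. So $g$ has bounded primitive near $L(q)$. Its gradient is bounded near $q$ and on compact subsets of $\Omega$.

Move the cut so that it ends at $q$. The integrability hypothesis of the colour-reversed Lemma 7.1 then follows from (7.5), (7.4) and (4.3). By (7.3), moving the cut back changes $R(w_{x_m},\cdot)$ by a piecewise constant multiple of $g$. So, for the original cut, this function has bounded primitive near $L(q)$.

Its boundary values near $L^\circ(q)$ are bounded by (7.5) and Lemma 4.4. Proposition 3.3 now bounds its gradient near $q$.

Next let $z'_m\to q$. Let $f$ and $u$ be corresponding real components of the second-variable gradients of $K^{-1}$ and $R$ at $z'_m$. Then $u=-K^{-1}D_{\gamma_1}f$. We have just shown that $f(w_x)$ and $u(w_x)$ are bounded near $L(p)$.

By the proof of Theorem 5.2, $f$ has bounded primitive near $L(p)$, and bounded gradient near $p$ and on compact subsets of $\Omega$. Move the cut to $p$, apply Lemma 7.1, and move it back. This shows that $u$ has bounded primitive near $L(p)$. Proposition 3.3 bounds $\nabla u$ near $p$. ∎

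### 7.3. Any number of cuts

**Proposition 7.3.** Let $J\ne\emptyset$, and take any disjoint cuts $(\gamma_j)_{j\in J}$. Let $p,q\in\Omega\cup\Gamma_1\cup\Gamma_2$ lie off the cuts. Then $M_J$ is bounded near $(p,q)$, except possibly when $p,q$ lie on the same arc $\Gamma_i$ and all the cuts end on that arc between them.

*Proof.* We use induction on $|J|$. We first find one system of cuts for which the bound holds.

Suppose one of the two arcs contains neither $p$ nor $q$. Let all cuts end on that arc. Then the integrands in (7.1) are bounded, by Theorem 5.2 and induction.

Otherwise $p$ and $q$ lie on different arcs. For $|J|=1$ use Lemma 7.2. For $|J|\ge2$, let all cuts end on the arc containing $q$, with at least one on each side of $q$. For every $j$, some other cut then fails to end between $q$ and the end of $\gamma_j$. So the integrands in (7.1) are again bounded.

Now pass from this system to the given one by (7.3). All terms with $J'\ne\emptyset$ are bounded. The term with $J'=\emptyset$ is bounded by Theorem 5.2, unless $p=q$ or both points lie on the same arc. In those cases, outside the stated exception, $\chi_j(p)=\chi_j(q)$ for some $j$. So that term vanishes. ∎

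To finish the proof of (a), let $\gamma_1,\dots,\gamma_{n-1}$ end on $\Gamma_2$, and let $\gamma_n$ end on $\Gamma_1$. For $z,z'\in\Omega$ off the cuts, the integrands in (7.1) are bounded up to the boundary. By Theorem 1(c) and induction, every $M_J$ with $\emptyset\neq J\subset\{1,\dots,n-1\}$ converges locally uniformly off its cuts, including on the diagonal.

The integrand in (7.2) is also bounded up to the boundary, so $\kappa_n$ converges. The limit is given by (7.1) and (7.2) with the limiting $M$ and $d\Sigma$. It therefore depends only on $S$.

Moments are polynomials in cumulants, and the sequences $v_{j,m}\to v_j$ were arbitrary. This proves Theorem 1(a). ∎

The bound on the integrand in (7.2) also shows that the limiting cumulants satisfy
$$\kappa_n\to0\quad\text{when one variable tends radially to a point of }\Gamma_1\text{ and the others are fixed}.\tag{7.6}$$

## 8. Proof of Theorem 1(b)

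Let $S$ be Lorentz-minimal. We use the continuum statement [CLR2, Proposition 2.21]. It gives pointwise real-linear isomorphisms $F\mapsto\psi_F$ and $F'\mapsto\psi'_{F'}$, one for each colour, with the following properties.

- The form $F\,dz+\bar F\,d\vartheta$ is closed exactly when $\psi_F$ is holomorphic in $\zeta$. The same holds for $\psi'$, with $\bar\vartheta$ in place of $\vartheta$.
- In that case the primitive $I$ is harmonic, and $\partial_\zeta I=(\partial_\zeta z)^{1/2}\psi_F$.
- We have $F'^Td\Sigma\,F=\frac12\operatorname{Re}(\psi_F\psi'_{F'}\,d\zeta)$.

Apply these maps, or their conjugates, to the two variables of $M$. Call the results $\Psi^{\pm\pm}(\zeta_1,\zeta_2)$, where a minus sign denotes conjugation. Each is holomorphic or antiholomorphic in each variable, according to the corresponding sign.

**The pole.** Formula (6.1) becomes
$$\psi_U(\zeta_1)=\frac14\int_\gamma\big(\Psi^{++}\psi_c\,d\zeta_2+\Psi^{+-}\overline{\psi_c\,d\zeta_2}\big).$$
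Compare this with the Cauchy integral $\frac1{2\pi i}\int_\gamma\psi_c\,d\zeta_2/(\zeta_2-\zeta_1)$. The primitive associated with the Cauchy integral also has properties 1 and 2 of §6. So the two primitives differ by a single-valued harmonic function that is bounded near the endpoints. Hence $\psi_U$ minus the Cauchy integral is holomorphic in $\mathbb D$.

Divide by the length of $\gamma$, shrink $\gamma$ to a point, and vary $c$. The maximum modulus principle gives, locally near the diagonal,
$$\Psi^{++}=\frac{2}{\pi i(\zeta_2-\zeta_1)}+O(1),\qquad\Psi^{+-}=O(1).\tag{8.1}$$

**Mixed differentials.** Apply the determinant formula (7.2) to disjoint interior paths. It shows that the mixed differential $d_1\cdots d_n\kappa_n$ equals
$$\mathcal K_n=(-1)^{n-1}4^{-n}\sum_{\sigma}\ \sum_{s\in\{\pm\}^n}\ \prod_{j=1}^n\Psi^{s_js_{\sigma(j)}}(\zeta_j,\zeta_{\sigma(j)})\,d\zeta_j^{s_j},$$
where $\sigma$ runs over the $n$-cycles.

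Fix the variables $2,\dots,n$ and tangent vectors at them. In the first variable, $\mathcal K_n$ is a finite sum of limits of forms $f\star g$. Near the boundary these $f,g$ are standard, and their gradients are bounded by Theorem 5.2. So the primitive of $\mathcal K_n$ in $\zeta_1$ tends to a constant at $\partial\mathbb D$.

For $n\ge3$, the coefficient of $d\zeta_1$ is meromorphic with at most simple poles. By (8.1), the residues at $\zeta_j$ coming from the cycles $k\to1\to j\to l$ and $k\to j\to1\to l$ cancel. So the primitive is harmonic in all of $\mathbb D$, and $\mathcal K_n=0$.

For $n=2$, (8.1) gives the singular part
$$-\frac1{2\pi^2}\operatorname{Re}\frac{d\zeta_1d\zeta_2}{(\zeta_1-\zeta_2)^2}.$$
There is no simple pole, because $\Psi^{++}(\zeta_1,\zeta_2)\Psi^{++}(\zeta_2,\zeta_1)$ is symmetric. This is also the singular part of $d_1d_2G$. The same argument therefore gives $\mathcal K_2=d_1d_2G$.

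**The constants of integration.** Put $\Delta_2=\kappa_2-G$, and $\Delta_n=\kappa_n$ for $n\ge3$. Take disjoint cuts from $v_1,\dots,v_n$ to $\Gamma_1$, and a point $u_j$ on each. The alternating sum of $\Delta_n$ over the $2^n$ choices of $v_j$ or $u_j$ is zero.

Let $u_n,u_{n-1},\dots,u_1$ tend to the boundary, one after another. By (7.6), only $\Delta_n(v_1,\dots,v_n)$ survives, so it is zero. Thus $\kappa_2=G$ and all higher cumulants vanish. ∎

## References

- [AIM] K. Astala, T. Iwaniec, G. Martin, *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane*, Princeton, 2009.
- [BCLR] M. Basok, D. Chelkak, B. Laslier, M. Russkikh, *Harmonic functions on Tutte embeddings and linearized Monge–Ampère equation*, arXiv:2511.06587.
- [BLR] M. Basok, B. Laslier, M. Russkikh, *T-embeddings as stationary measures on T-graphs*, arXiv:2610.24180.
- [BMR] N. Berestycki, S. Mason, L. Rey, *Massive holomorphicity of near-critical dimers and sine-Gordon model*, arXiv:2603.06498.
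- [BNR1] T. Berggren, M. Nicoletti, M. Russkikh, *Perfect t-embeddings of uniformly weighted Aztec diamonds and tower graphs*, arXiv:2303.10045.
- [BNR2] T. Berggren, M. Nicoletti, M. Russkikh, *Perfect t-embeddings of doubly periodic Aztec diamonds*, arXiv:2508.04938.
- [CLR1] D. Chelkak, B. Laslier, M. Russkikh, *Dimer model and holomorphic functions on t-embeddings of planar graphs*, Proc. London Math. Soc. 126 (2023).
- [CLR2] D. Chelkak, B. Laslier, M. Russkikh, *Bipartite dimer model: perfect t-embeddings and Lorentz-minimal surfaces*, arXiv:2109.06272.
- [Du] J. Dubédat, *Dimers and analytic torsion I*, arXiv:1110.2808.
- [Hu] J. Huang, *Height fluctuation for lozenge tilings of polygons*, arXiv:2609.04789.
- [Ke] R. Kenyon, *Dominos and the Gaussian free field*, Ann. Probab. 29 (2001).
- [KS] R. Kenyon, S. Sheffield, *Dimers, tilings and trees*, J. Combin. Theory Ser. B 92 (2004).
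- [Ku] E. Kuo, *Applications of graphical condensation for enumerating matchings and tilings*, Theoret. Comput. Sci. 319 (2004).
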